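# Deterministic Particle Approximation of the Landau Equation: A Convergent Stein Score Approach

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the approximation of the spatially homogeneous Landau equation with Coulomb interaction by deterministic particles. The particles are driven by the score of their own distribution, which has to be estimated from them. Existing convergence results either keep a regularization fixed or assume that the score is learned accurately. We estimate the score by a convex program built on Stein's identity, and show that this choice makes the scheme stable in relative entropy. The scheme conserves mass, momentum and energy exactly. For every $\varepsilon>0$, it can be tuned to converge to the solution of the unregularized equation at rate $N^{-1/2+\varepsilon}$ on finite time intervals. The result covers a class of smooth initial densities that includes all finite Gaussian mixtures. The exponent $1/2$ is the best possible for independently sampled initial particles.

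## 1 Introduction

Collisions in a plasma are described by the Landau equation. In the spatially homogeneous case, the velocity density $f=f_t(v)$, $v\in\mathbb R^3$, solves

$$\partial_tf=Q(f,f),\qquad Q(h,f)=\nabla\cdot\{(A*h)\nabla f-(A*\nabla h)f\},\qquad A(z)=\frac{|z|^2I-zz^T}{|z|^3}.\tag{1}$$

Let $s=\nabla\log f$ be the score. Then (1) says that $f$ is transported by the field

$$u(v)=-\int A(v-w)\{s(v)-s(w)\}f(w)\,dw.\tag{2}$$

A deterministic particle method moves $N$ points along (2), with $f$ replaced by their empirical measure $\mu$ and $s$ by an estimate computed from $\mu$. Our task is to construct such a method and prove that it converges to the solution of (1).

Two difficulties arise. First, the score is estimated from particles that earlier estimates have already moved, so theory for independent samples does not apply. Second, the estimate must resolve finer scales as $N$ grows. The Lipschitz constant of the dynamics then diverges, and direct stability bounds grow exponentially in it.

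This article resolves both difficulties through the choice of the score estimator. We first review the problem, then explain the idea and state our contributions.

### 1.1 Particle methods, scores and the convergence problem

Treating diffusion as transport by an estimated score goes back to Degond and Mustieles (1990). For the Landau equation, Carrillo et al. (2020) introduced a conservative method that obtains the score from a mollified density. Carrillo, Delgadino and Wu (2023) proved its mean-field limit for a fixed mollifier. That limit solves a regularized equation, not (1).

Ilin, Hu and Wang (2025) and Huang and Wang (2025) learn the score with a neural network. Their error bounds, and the stability estimate of Ilin and Hu (2025) for Coulomb interaction, are stated for densities and in terms of the score error. They do not bound that error for a finite particle system. To our knowledge, no deterministic particle method has been proved to converge to (1).

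More is known when the particles are driven by Brownian noise. Rates are available for hard, Maxwellian and some moderately soft potentials (Fournier and Hauray, 2016; Fournier and Guillin, 2017; Carrillo, Feng et al., 2024). For Coulomb interaction, Feng and Wang (2025) and Tabary (2025a) proved convergence without a rate.

### 1.2 Direct score estimation

Our starting point is the nonparametric integrative Tweedie method of Luo, Banerjee, Mukherjee and Sun (2023). In an empirical Bayes problem with side information, they estimate a conditional score by a quadratic program derived from a Stein discrepancy, with no intermediate density estimate. They then convert bounds in a kernel norm into $L^p$ bounds by shrinking the bandwidth. Related estimators are due to Hyvärinen (2005) and Li and Turner (2018), and Maoutsa, Reich and Opper (2020) used one to simulate Fokker–Planck equations.

A score fitted in this way satisfies a penalized Stein identity under the empirical measure, however dependent the points are. This is the property we exploit. With the fitted score held fixed, the divergence of the particle vector field is a Stein operator applied to that score. The fitting equations therefore determine the rate at which phase volume expands, and they make this rate a square.

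Tracking the joint entropy of deterministic particles is an idea of Banerjee, Balasubramanian and Ghosal (2025). He et al. (2026) extended it to regularized Stein variational gradient descent. Those papers concern time averages and a fixed, known target. We compare with the unknown, moving solution of (1), following the relative entropy method of Jabin and Wang (2018); see Tabary (2025b) for its use in weak–strong stability for (1).

### 1.3 Our contributions

**Methodological contributions.** We give an explicit scheme with one integer tuning parameter. The score solves a linear system, so no assumption on the success of a training procedure is needed. The scheme is exactly conservative, and one evaluation of its vector field costs $O(N^2)$ operations.

**Theoretical contributions.** We prove convergence to (1) at rate $N^{-1/2+\varepsilon}$, uniformly on $[0,T]$, with the cutoff on $A$ and the smoothing of the score both removed as $N\to\infty$. We also prove propagation of chaos in total variation and bound the error of the fitted score along the trajectory. The convergence results persist under explicit time stepping.

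Section 2 presents the method, Section 3 the theory, and Section 4 a discussion. All proofs are in the Supplement.

## 2 Methodology

Write $z=v-w$, $\nabla^-=\nabla_v-\nabla_w$ and $g^-(v,w)=g(v)-g(w)$. We replace $A$ by the smooth matrix $A_r(z)=\chi(|z|/r)A(z)$, where $\chi\ge0$ is specified in Section 2.3. For a probability measure $\mu$ and vector fields $g,h$, define

$$B_\mu(g,h)=\frac12\iint g^-\cdot A_rh^-\,d\mu\,d\mu,\qquad L_\mu(g)=\frac12\iint\nabla^-\cdot(A_rg^-)\,d\mu\,d\mu.$$

The form $B_\mu$ is positive semidefinite. It is the form behind the Landau metric of Carrillo, Delgadino, Desvillettes and Wu (2024), which also underlies the variational scheme of Huang and Wang (2024).

### 2.1 The oracle score

**Proposition 1.** *Let $p$ be a smooth positive density with bounded score $s$. For every $g\in C_c^1$, we have $B_p(s,g)+L_p(g)=0$. Consequently,*

$$B_p(g,g)+2L_p(g)=B_p(g-s,g-s)-B_p(s,s).$$

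The left side involves $p$ only through averages, so it can be evaluated on particles.

Only a conditional score matters here. In the variables $(v+w,|z|,z/|z|)$, the operator $A_r\nabla^-$ differentiates only in $z/|z|$. Thus $A_rs^-$ is determined by the law of the direction of a pair given its momentum and energy. These two conserved quantities play the role of side information.

### 2.2 Score estimation via convex programming

Let $V=(v_1,\dots,v_N)$ and $\mu=N^{-1}\sum_i\delta_{v_i}$. Let $\mathcal G$ be a finite-dimensional space of vector fields, equipped with the $H^4(\mathbb R^3)$ inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. Define

$$\hat s=\operatorname*{arg\,min}_{g\in\mathcal G}\ B_\mu(g,g)+2L_\mu(g)+\eta\|g\|^2.\tag{3}$$

Equivalently,

$$B_\mu(\hat s,g)+L_\mu(g)+\eta\langle\hat s,g\rangle=0\qquad\text{for all }g\in\mathcal G.\tag{4}$$

The particles follow

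$$\dot v_i=U_i(V):=u_i[\hat s],\qquad u_i[g]=-\frac1N\sum_{j=1}^NA_r(v_i-v_j)\{g(v_i)-g(v_j)\}.\tag{5}$$

### 2.3 Computational details

***1. Tuning.*** Fix an integer $k\ge40$ and set

$$r=1/\lceil N^{1/k}\rceil,\qquad R=r^{-3},\qquad \eta=r^{-22}/N.$$

Note that $r^k\le1/N$.

***2. The spline space.*** Let $\Omega=[-3R,3R]^3$. Each component of a field in $\mathcal G$ is a combination of the tensor-product B-splines of degree $k$, with knots $r\mathbb Z^3$, that are supported in $\Omega$. Hence $\dim\mathcal G=O(r^{-12})$.

***3. The cutoff.*** The function $\chi:[0,\infty)\to[0,2]$ is smooth, vanishes near $0$, is at least $1/2$ on $[1/2,\infty)$, and equals $1$ on $[1,\infty)$. As in high-order vortex methods (Beale and Majda, 1982), we impose

$$\int_0^1\{1-\chi(\rho)\}\rho^j\,d\rho=0,\qquad 1\le j\le k.\tag{6}$$

To construct $\chi$, take a cutoff that rises to $1$ on a very short interval. Then correct its $k$ small moments by a small smooth function supported in $(1/2,1)$.

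**Proposition 2.** *Equation (5) defines a global flow of $C^1$ diffeomorphisms that conserves $\sum_iv_i$ and $\sum_i|v_i|^2$. Moreover, $\|\hat s\|\le Cr^{20}N$ and $|U_i|\le CN$.*

## 3 Theory

Fix $T<\infty$. Constants $C,c>0$ may depend on $k$, $T$, $f$ and the fixed cutoffs and kernels, but not on $N$. Throughout, $N$ is sufficiently large.

**Assumption 1.** The probability densities $f_t$ form a smooth solution of (1) on $[0,T]$, and $\sup_{t,v}(1+|v|)^\ell|\nabla^jf_t(v)|<\infty$ for all $j,\ell\ge0$.

**Assumption 2.** For every $j\ge1$ and $\iota\in(0,1/2)$, we have $|\nabla^jf_0|\le C_{j,\iota}f_0^{1-\iota}$.

Guillen and Silvestre (2025) prove that every nonnegative initial datum bounded by a Maxwellian launches a global smooth solution, in the Schwartz class for $t>0$. Suppose that the derivatives of $f_0$ are also bounded by Maxwellians. Then local existence in Gaussian-weighted Sobolev spaces (Henderson, Snelson and Tarfulea, 2019) and uniqueness (Fournier, 2010) extend the bounds to $t=0$, so Assumption 1 holds for every $T$. In particular, every finite mixture of nondegenerate Gaussians satisfies both assumptions.

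Assumption 2 concerns only the initial density. The equation propagates it.

**Lemma 1.** *Under Assumptions 1 and 2, for all $j\ge1$ and $\iota\in(0,1/2)$, we have $|\nabla^jf_t|\le C_{j,\iota}f_t^{1-\iota}$ on $[0,T]$.*

### 3.1 Stein's identity, phase volume and relative entropy

Let $v_1(0),\dots,v_N(0)$ be independent with density $f_0$. This is the only randomness. Let $F_t$ be the joint density of $V(t)$.

To control the score in the tails, let $m$ be the probability density proportional to $(1+|v|^2)^{-2}$, and put

$$\bar f_t=(1-N^{-1})f_t+N^{-1}m,\qquad\bar s_t=\nabla\log\bar f_t,\qquad\delta=r^{-33}/N\asymp N^{-1+33/k}.$$

These objects are used only in the analysis. We follow the log-likelihood ratio along the trajectory,

$$\mathcal H_t=\frac1N\log\frac{F_t}{\bar f_t^{\otimes N}}(V(t)).$$

By Liouville's formula, $\dot{\mathcal H}_t=\Psi(t,V(t))$, where

$$\Psi(t,V)=-\frac1N\operatorname{div}U(V)-\frac1N\sum_i\{\partial_t\log\bar f_t(v_i)+U_i(V)\cdot\bar s_t(v_i)\}.\tag{7}$$

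Partition $\Omega$ into *fine cubes* of side $r^2$. Let $\mathcal P$ consist of the functions that are polynomials of degree at most $k$ on each fine cube and constant outside $\Omega$. We measure the distance from $\mu$ to $\bar f_t$ by

$$D(t,V)=\frac1N+\sup_{\psi\in\mathcal P,\ |\psi|\le1}\Big\{\int\psi\,d(\mu-\bar f_t)-\int\psi^2\bar f_t\Big\}\in[1/N,\,3].$$

The next two results are stated under Assumptions 1 and 2.

**Proposition 3.** *For every $t\le T$ and every configuration $V$,*

$$\Psi+\tfrac12B_\mu(\hat s-\bar s,\hat s-\bar s)\le C\,(D+r^{-3}D^{3/2}+\delta).\tag{8}$$

**Lemma 2.** *For each $t\le T$, we have $\mathbb P\{D(t,V(t))>\mathcal H_t+\delta\}\le\exp(-r^{-33}/2)$.*

The coefficient of $D$ in (8) does not depend on $r$. This is what prevents the exponential loss described in Section 1.

### 3.2 Convergence rates

Let $\varphi\in C_c^\infty(\mathbb R^3)$ have integral one and vanishing moments of orders $1,\dots,k-1$. Put $\varphi_r=r^{-3}\varphi(\cdot/r)$.

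**Theorem 1.** *Under Assumptions 1 and 2, the following hold.*

*(a) With probability at least $1-\exp(-N^{32/k})$,*

$$\sup_{t\le T}\|\varphi_r*\mu_t-f_t\|_{L^1}\le C\sqrt\delta\qquad\text{and}\qquad\int_0^TB_{\mu_t}(\hat s_t-\bar s_t,\hat s_t-\bar s_t)\,dt\le C\delta.$$

*(b) For every $t\le T$, we have $\mathrm{KL}(F_t\,\|\,\bar f_t^{\otimes N})\le CN^{33/k}$. The joint law of any $n\le N$ particles is within $C\sqrt{n\delta}$ of $f_t^{\otimes n}$ in total variation.*

**Remark 1.** Since $\sqrt\delta\le CN^{-1/2+17/k}$, taking $k$ large gives the rate $N^{-1/2+\varepsilon}$. For $\psi\in C_b^k$, smoothing by $\varphi_r$ changes $\int\psi\,d\mu_t$ by $O(1/N)$, so the raw particle averages converge at the same rate. The central limit theorem at $t=0$ shows that the exponent $1/2$ cannot be improved.

We outline the argument for Proposition 3. The function $\Psi$ has three main parts.

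- The first is a negative square, produced by (4).
- The second is quadratic in $\mu-\bar f$. Its kernel has the Coulomb singularity $|z|^{-1}$, which is locally square integrable in $\mathbb R^3$. This gives the term $CD$.
- The third comes from the dependence of $\hat s$ on the particles. We bound it by converting the empirical form $B_\mu$ into local uniform norms at scale $r$. This step is the counterpart of the norm conversion in Luo et al. (2023).

Lemma 2 and Gronwall's inequality then give the theorem.

### 3.3 Convergence under time stepping

**Theorem 2.** *Replace (5) by $V(t+\tau)=V(t)+\tau U(V(t))$ with $\tau=N^{-5}$. Under Assumptions 1 and 2, the $L^1$ bound in Theorem 1(a) and all of Theorem 1(b) hold at the times $t\in\tau\mathbb N\cap[0,T]$.*

The resulting algorithm uses polynomially many arithmetic operations.

### 3.4 Benefits and caveats

The theory requires no short-time or near-equilibrium assumption, and no hypothesis on the numerical solution. On the other hand, the constants grow with $T$ and $k$, and we have not optimized the powers of $r$ or the step size. The tuning is chosen for the proof, and we report no numerical experiments. We also do not claim an exact discrete entropy inequality.

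## 4 Discussion

Fitting the score through Stein's identity gives a deterministic particle method whose convergence to the Landau equation can be proved at a nearly optimal rate. The proof depends on (4), so it does not cover the mollified scheme of Carrillo et al. (2020) or approximately trained networks. Three further directions are (a) bounds that are uniform in time, (b) faster rates from carefully placed initial particles, and (c) the spatially inhomogeneous equation.

---

# Supplement

The proofs follow the order of the main text. We use repeatedly that $\|g\|_{C^2}\le C\|g\|$ and

$$|A_r|\le C|z|^{-1},\qquad|\nabla A_r|\le C|z|^{-2},\qquad|\nabla^jA_r|\le Cr^{-1-j}.$$

## S1 Proofs of Propositions 1 and 2

Since $p(v)p(w)s^-=\nabla^-\{p(v)p(w)\}$, integration by parts gives $B_p(s,g)=-L_p(g)$. Completing the square proves Proposition 1.

The system (4) is positive definite and its coefficients are $C^2$ in $V$. Hence $U$ is $C^2$. Taking $g=\hat s$ gives $\eta\|\hat s\|^2\le|L_\mu(\hat s)|\le Cr^{-2}\|\hat s\|$. This yields the stated bounds, and therefore a global flow.

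Symmetrizing in the two particle indices gives, for every field $h$,

$$\frac1N\sum_iU_i\cdot h(v_i)=-B_\mu(\hat s,h).\tag{S1}$$

The right side vanishes for constant $h$. It also vanishes for $h(v)=v$, because $A_r(z)z=0$. This proves conservation. ∎

## S2 Proof of Lemma 1

Put $a=A*f$ and $\mathcal L=\partial_t-a:\nabla^2$. The matrix $a$ is positive semidefinite with bounded derivatives of all orders, and (1) reads $\mathcal Lf=8\pi f^2\ge0$.

For a unit vector $e$, the function $e^Tae$ is nonnegative with bounded Hessian. Hence $|\partial_l(e^Tae)|\le C(e^Tae)^{1/2}$. Diagonalizing a symmetric matrix $M$ gives the classical inequality of Oleinik,

$$|\partial_la:M|\le C\{\operatorname{tr}(MaM)\}^{1/2}.$$

Let $Y=(\partial^\beta f)_{|\beta|\le j}$ and $\mathcal E=\sum_\beta\nabla Y_\beta^T\,a\,\nabla Y_\beta$. Differentiate the equation. Terms with exactly one derivative on $a$ are controlled by the last display. The other terms on the right side are $O(|Y|)$. Thus

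$$|\mathcal LY|\le C|Y|+C\mathcal E^{1/2}.$$

Let $p=1/(1-\iota)\in(1,2)$, $\epsilon>0$ and $W=(|Y|^2+\epsilon^2)^{p/2}$. As a function of $Y$, $W$ has Hessian at least $p(p-1)W^{1-2/p}I$. Therefore

$$\mathcal LW\le pW^{1-2/p}\{C|Y|^2+C|Y|\mathcal E^{1/2}-(p-1)\mathcal E\}\le C_pW,$$

where $C_p$ does not depend on $\epsilon$.

By Assumption 2, $|Y|^p\le Kf_0$ at time zero for some $K$. The function $Z=e^{-C_pt}W-Kf$ satisfies $\mathcal LZ\le0$. It is at most $\epsilon^p$ at time zero and in the limit $|v|\to\infty$. The maximum principle gives $Z\le\epsilon^p$. Letting $\epsilon\to0$ yields $|Y|^p\le Ke^{C_pT}f$. ∎

## S3 Proof of Proposition 3

Fix $t$ and $V$. Write $\nu=\mu-\bar f$ and $\Omega_0=[-R,R]^3$. Let $\|\cdot\|_2$ denote the norm of $L^2(\bar f)$, or of $L^2(\bar f\otimes\bar f)$ for functions of a pair. Put

$$[\psi]=\max_{0\le j\le k}r^j\|\nabla^j\psi\|_\infty.$$

Let $Q_r$ be $Q$ with $A_r$ in place of $A$, and define

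$$\Gamma(v,w)=(\nabla^-+\bar s^-)\cdot(A_r\bar s^-),\qquad\zeta=\frac{Q_r(\bar f,\bar f)-\partial_t\bar f}{\bar f},\qquad\omega=\frac m{N\bar f}\in(0,1].$$

The dependence of $\hat s$ on $V$ contributes the following term to $\operatorname{div}U$:

$$\mathcal T=\sum_{i=1}^N\sum_{l=1}^3\big(u_i[\partial_{il}\hat s]\big)_l,$$

where $\partial_{il}$ is the derivative in the $l$th coordinate of $v_i$.

We need three lemmas, which are proved in Section S3.1.

**Lemma 3.**

1. *For each $j\ge1$, we have $|\nabla^j\bar f|\le C\bar f/r$ and $|\nabla^j\log\bar f|\le C/r$.*
2. *Outside $\Omega_0$, we have $|\bar s|+|\nabla\bar s|\le Cr^3$. Also $\bar f(\Omega_0^c)\le C/N$.*
3. *We have $\|\Gamma\|_2\le C$, and $|\nabla^j\Gamma|\le Cr^{-3-j}$ for each $j\ge0$.*
4. *We have $|\zeta|\le C\delta+C\omega$.*

**Lemma 4.** *If $S$ is a union of fine cubes and possibly $\Omega^c$, then*

$$|\mu(S)-\bar f(S)|\le\tfrac12\bar f(S)+3D.\tag{S2}$$

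*For every $\psi\in C_b^k$,*

$$\Big|\int\psi\,d\nu\Big|\le C\big(\sqrt D\,\|\psi\|_2+D\,[\psi]\big).\tag{S3}$$

**Lemma 5.** *We have $|\mathcal T|\le Cr^{-22}(1+\|\hat s\|)\sqrt{1+D/\eta}$.*

**Step 1: decomposition.** Since $A_r$ vanishes near zero, there are no self-interaction terms. Differentiating (5) and symmetrizing gives

$$\operatorname{div}U=-NL_\mu(\hat s)+\mathcal T.$$

Put $\Lambda(g)=L_\mu(g)+B_\mu(g,\bar s)$. By (7) and (S1),

$$\Psi=\Lambda(\hat s)-\int\partial_t\log\bar f\,d\mu-\mathcal T/N.$$

We have $\Lambda(\bar s)=\frac12\iint\Gamma\,d\mu\,d\mu$. The symmetric function $\Gamma$ satisfies

$$\Gamma(v,w)\bar f(v)\bar f(w)=\nabla^-\cdot\big[A_r\nabla^-\{\bar f(v)\bar f(w)\}\big].$$

Hence $\int\Gamma(v,w)\bar f(w)\,dw=Q_r(\bar f,\bar f)(v)/\bar f(v)$, and the integral of $\Gamma$ against $\bar f\otimes\bar f$ is zero. Expanding $\mu=\bar f+\nu$ gives

$$\Psi=\Lambda(\hat s-\bar s)+\frac12\iint\Gamma\,d\nu\,d\nu+\int\zeta\,d\mu-\frac{\mathcal T}N.\tag{S4}$$

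**Step 2: the Stein term.** Let $h$ be the product of $\bar s$ and a smooth cutoff at scale $R$ that equals one on $\Omega_0$ and vanishes outside $2\Omega_0$. Let $s^\circ$ be a local spline quasi-interpolant of $h$ (de Boor and Fix, 1973). It is supported within $Cr$ of the support of $h$, so $s^\circ\in\mathcal G$. It satisfies

$$\|\nabla^j(h-s^\circ)\|_\infty\le Cr^{k+1-j}\|\nabla^{k+1}h\|_\infty,\qquad0\le j\le4.$$

Put $e_0=\bar s-s^\circ$. By parts 1 and 2 of Lemma 3,

$$\|s^\circ\|^2\le Cr^{-2}R^3=Cr^{-11},\qquad|e_0|+|\nabla e_0|\le Cr^{k-1}+Cr^3\mathbf 1_{\Omega_0^c}.$$

By (S2), $\mu(\Omega_0^c)\le CD$. It follows that

$$|\Lambda(e_0)|+B_\mu(e_0,e_0)\le Cr^{-2}\int(|e_0|+|\nabla e_0|)\,d\mu\le C(\delta+D).$$

Now apply (4) to $e_1=\hat s-s^\circ=(\hat s-\bar s)+e_0\in\mathcal G$. This gives

$$\begin{aligned}\Lambda(e_1)&=-B_\mu(\hat s-\bar s,e_1)-\eta\langle\hat s,e_1\rangle\\&\le-\tfrac12B_\mu(\hat s-\bar s,\hat s-\bar s)+\tfrac12B_\mu(e_0,e_0)-\tfrac\eta2\|\hat s\|^2+\tfrac\eta2\|s^\circ\|^2.\end{aligned}$$

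Since $\hat s-\bar s=e_1-e_0$ and $\eta r^{-11}=\delta$, we obtain

$$\Lambda(\hat s-\bar s)\le-\tfrac12B_\mu(\hat s-\bar s,\hat s-\bar s)-\tfrac\eta2\|\hat s\|^2+C(D+\delta).\tag{S5}$$

**Step 3: the quadratic term.** Let $\psi(v)=\int\Gamma(v,w)\,d\nu(w)$. Apply (S3) in $w$ to $\Gamma$ and to its $v$-derivatives. Part 3 of Lemma 3 and $D\le3$ give

$$[\psi]\le Cr^{-3}\sqrt D,\qquad\|\psi\|_2\le C(\sqrt D\,\|\Gamma\|_2+r^{-3}D).$$

A second application of (S3) yields

$$\Big|\iint\Gamma\,d\nu\,d\nu\Big|\le C(D+r^{-3}D^{3/2}).\tag{S6}$$

**Step 4: the remaining terms.** Part 1 of Lemma 3 gives $[\omega]\le C$. Also $\|\omega\|_2^2\le\int\omega\bar f=1/N\le D$. Thus $\int\omega\,d\mu\le CD$ by (S3), and part 4 gives $|\int\zeta\,d\mu|\le C(D+\delta)$.

Finally, Lemma 5, the definition of $\eta$ and Young's inequality give

$$|\mathcal T|/N\le C\eta(1+\|\hat s\|)\sqrt{1+D/\eta}\le\tfrac\eta2\|\hat s\|^2+C(\eta+D).$$

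Insert these two bounds, (S5) and (S6) into (S4). Since $\eta\le\delta$, this proves (8). ∎

### S3.1 Proofs of the lemmas used for Proposition 3

**Proof of Lemma 3.** We use $f\le Cm^2$, $f\le2\bar f$, $m\le N\bar f$ and $|\nabla^jm|\le Cm$.

*Part 1.* By Lemma 1,

$$|\nabla^j\bar f|\le Cf^{1-2\iota}f^\iota+Cm/N\le CN^{2\iota}\bar f.$$

The derivative $\nabla^j\log\bar f$ is a polynomial of degree at most $j$ in the ratios $\nabla^i\bar f/\bar f$, $1\le i\le j$. Take $\iota=1/(2jk)$.

*Part 2.* Write $\log\bar f=\log(m/N)+\log\{1+(N-1)f/m\}$. For $|v|\ge R$, the first two derivatives of each term are $O(1/|v|)$. For the second term, this follows from Assumption 1 and $N\le R^k$. The same two facts give the bound on $\bar f(\Omega_0^c)$.

*Part 3.* With $b_r=\nabla\cdot A_r$, we have

$$\Gamma=A_r:\{\nabla\bar s(v)+\nabla\bar s(w)\}+\bar s^-\cdot A_r\bar s^-+2b_r\cdot\bar s^-.$$

The derivative bounds follow from part 1.

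Lemma 1 with $\iota=1/8$ gives $|\nabla^j\bar f|\le C\bar f^{3/4}m^{1/4}$. Hence $q=\bar f^{1/2}$ satisfies

$$q\,(1+|\bar s|^2+|\nabla\bar s|)+|\nabla q|+|\nabla^2q|\le Cm^{1/2}.$$

By the mean value theorem for $|z|\le1$, and directly for $|z|>1$,

$$q(v)q(w)|\bar s^-|=2|q(w)\nabla q(v)-q(v)\nabla q(w)|\le C\min(1,|z|)\{m(v)m(w)\}^{1/2}.$$

Therefore $\Gamma^2\bar f(v)\bar f(w)\le C|z|^{-2}m(v)m(w)$, which is integrable on $\mathbb R^6$.

*Part 4.* By (6), $A-A_r$ has vanishing moments through order $k-1$. Taylor's formula gives

$$\|(A-A_r)*h\|_\infty\le Cr^{k+2}\|\nabla^kh\|_\infty.$$

Expanding the divergence in (1) gives

$$Q_r(h,g)=\sum_{i,l}\{((A_r)_{il}*h)\,\partial_{il}g-((A_r)_{il}*\partial_{il}h)\,g\},$$

where, in this display only, $\partial_{il}$ is a second derivative in $v$. The same formula holds for $Q$. With $\theta=1/N$,

$$Q_r(\bar f,\bar f)-\partial_t\bar f=(1-\theta)(Q_r-Q)(f,f)+\theta(1-\theta)Q_r(m-f,f)+\theta Q_r(\bar f,m).$$

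The first two terms are bounded by $C(r^{k+2}+\theta)(f+|\nabla^2f|)$, which is at most $C\delta\bar f$ by part 1. The last is bounded by $C\theta m=C\omega\bar f$. ∎

**Proof of Lemma 4.** Let $\psi\in\mathcal P$. Test the definition of $D$ with $\pm\lambda\psi$, where $\lambda=\min(\sqrt D/\|\psi\|_2,\,1/\|\psi\|_\infty)$. This gives

$$\Big|\int\psi\,d\nu\Big|\le2\sqrt D\,\|\psi\|_2+D\|\psi\|_\infty.\tag{S7}$$

Taking $\psi=\mathbf 1_S$ proves (S2). In particular, $(\mu+\bar f)(\Omega^c)\le CD$.

For $\psi\in C_b^k$, let $\tilde\psi\in\mathcal P$ be a Taylor polynomial of degree $k-1$ on each fine cube, and zero outside $\Omega$. On $\Omega$,

$$|\psi-\tilde\psi|\le Cr^{2k}\|\nabla^k\psi\|_\infty\le Cr^k[\psi]\le CD[\psi].$$

Thus $|\int(\psi-\tilde\psi)\,d\nu|\le CD[\psi]$ and $\|\tilde\psi\|_2\le\|\psi\|_2+CD[\psi]$. Applying (S7) to $\tilde\psi$ proves (S3). ∎

**Proof of Lemma 5.** Let $g_1,\dots,g_M$ be a basis of $\mathcal G$ that is orthonormal for $B_\mu+\eta\langle\cdot,\cdot\rangle$ at the given configuration. Here $M\le Cr^{-12}$. For $g\in\mathcal G$, define the symmetric function

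$$\xi_g(v,w)=\tfrac12(\nabla^-+\hat s^-)\cdot(A_rg^-).$$

Then $B_\mu(\hat s,g)+L_\mu(g)=\iint\xi_g\,d\mu\,d\mu$. Differentiating (4) with $g$ fixed gives

$$B_\mu(\partial_{il}\hat s,g)+\eta\langle\partial_{il}\hat s,g\rangle=-\frac2N\int\partial_{v^l}\xi_g(v_i,w)\,d\mu(w).\tag{S8}$$

Expand $\partial_{il}\hat s$ in the basis and apply the Cauchy–Schwarz inequality:

$$|\mathcal T|\le2\sum_{a=1}^M\Big(\frac1N\sum_i|u_i[g_a]|^2\Big)^{1/2}\Big(\iint|\nabla_v\xi_{g_a}|^2\,d\mu\,d\mu\Big)^{1/2}.\tag{S9}$$

Since $A_r^2\preceq Cr^{-1}A_r$, we have $N^{-1}\sum_i|u_i[g_a]|^2\le Cr^{-1}B_\mu(g_a,g_a)\le Cr^{-1}$.

It remains to bound the second factor. Partition $\Omega$ into *cells* of side $r$, the cubes of the spline grid. Call a cell $E$ *full* if $\bar f(E)\ge C_0D$, where $C_0$ is a large constant chosen below.

*Pairs of full cells.* Let $\alpha_r(z)=\chi(|z|/r)|z|^{-3}$ and $G=z\times g^-$. Then

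$$A_rg^-=-\alpha_r\,z\times G,\qquad g^-\cdot A_rg^-=\alpha_r|G|^2.$$

On a product $E\times E'$ of cells, $G$ is a polynomial of degree at most $3k+1$. Let $G_*$ be the supremum of $|G|$ there. Rescaling and equivalence of norms on polynomials give $|\nabla^jG|\le Cr^{-j}G_*$. Since $|\nabla^j(\alpha_rz)|\le Cr^{-2-j}$, we get

$$|\nabla_v\xi_g|\le Cr^{-4}(1+\|\hat s\|)\,G_*\qquad\text{on }E\times E'.\tag{S10}$$

Choose subcubes of $E$ and $E'$ of side $r/4$ at distance at least $r/2$ from each other. This is possible even when $E=E'$. On their product, $\alpha_r\ge cR^{-3}=cr^9$, and equivalence of norms gives $\sup|G|\ge cG_*$.

By the gradient bound on $G$, these subcubes contain unions $S,S'$ of fine cubes, each of volume at least $cr^3$, such that $|G|\ge cG_*$ on $S\times S'$. Because $|\nabla\log\bar f|\le C/r$, we have $\bar f(S)\ge c\bar f(E)$ and $\bar f(S')\ge c\bar f(E')$.

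Suppose that both cells are full. For $C_0$ large enough, (S2) gives $\mu(S)\ge c\mu(E)$ and $\mu(S')\ge c\mu(E')$. Hence

$$\iint_{E\times E'}\alpha_r|G|^2\,d\mu\,d\mu\ge cr^9\mu(E)\mu(E')\,G_*^2.$$

Combining this with (S10), the pairs of full cells contribute at most $Cr^{-17}(1+\|\hat s\|)^2B_\mu(g,g)$ to $\iint|\nabla_v\xi_g|^2\,d\mu\,d\mu$.

*All other pairs.* By (S2), the cells that are not full, together with $\Omega^c$, have $\mu$-mass at most $Cr^{-12}D$. Everywhere,

$$|\nabla_v\xi_g|\le Cr^{-3}(1+\|\hat s\|)\|g\|.\tag{S11}$$

These pairs therefore contribute at most $Cr^{-18}(1+\|\hat s\|)^2D\|g\|^2$.

Finally, $B_\mu(g_a,g_a)\le1$ and $\|g_a\|^2\le1/\eta$. So (S9) is at most

$$Cr^{-12}\,r^{-1/2}\,r^{-9}(1+\|\hat s\|)\sqrt{1+D/\eta},$$

which proves the lemma. ∎

## S4 Proof of Lemma 2

Fix $\psi\in\mathcal P$ with $|\psi|\le1$. Let $Z=\int e^\psi\bar f_t$ and $p=e^\psi\bar f_t/Z$. Then

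$$\exp\Big[N\Big\{\int\psi\,d\mu_t-\log Z-\mathcal H_t\Big\}\Big]=\frac{p^{\otimes N}}{F_t}(V(t)),$$

and the right side has expectation at most one. Also $\log Z\le\int(\psi+\psi^2)\bar f_t$. By Markov's inequality,

$$\mathbb P\Big\{\int\psi\,d(\mu_t-\bar f_t)-\int\psi^2\bar f_t>\mathcal H_t+x\Big\}\le e^{-Nx}.$$

Since $\dim\mathcal P\le Cr^{-15}$, the unit ball of $\mathcal P$ has a $1/N$-net in the uniform norm with at most $(3N)^{Cr^{-15}}\le\exp(r^{-16})$ elements. The expression maximized in the definition of $D$ is $4$-Lipschitz on this ball. A union bound with $x=\delta-5/N$ bounds the probability in the lemma by

$$\exp(r^{-16}+5-r^{-33})\le\exp(-r^{-33}/2).\qquad∎$$

## S5 Proof of Theorem 1

Write $D_t=D(t,V(t))$, and call $t$ *good* if $D_t\le\mathcal H_t+\delta$. Consider the event that $T$ is good and that the other times which are not good have Lebesgue measure at most $N^{-3}$. By Lemma 2, Fubini's theorem and Markov's inequality, this event fails with probability at most

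$$(1+TN^3)\exp(-r^{-33}/2)\le\exp(-N^{32/k}).$$

We work on this event.

**The entropy bound.** Since $\bar f_0\ge(1-1/N)f_0$, we have $\mathcal H_0\le2/N$. Since $D\le3$, inequality (8) gives $\dot{\mathcal H}_t\le Cr^{-3}$ at all times.

Let $y(t)=\max(\mathcal H_t,0)+\delta$. At good times with $y(t)\le r^6$, (8) gives $\dot{\mathcal H}_t\le Cy(t)$. Hence, up to the first time that $y$ reaches $r^6$,

$$y(t)\le C\delta+C\int_0^ty(t')\,dt'.$$

Gronwall's inequality gives $y\le C\delta$ up to that time. Because $k\ge40$, we have $\delta/r^6=r^{-39}/N\to0$. So $y$ never reaches $r^6$. We conclude that $\mathcal H_t\le C\delta$ on $[0,T]$, and that $D_t\le C\delta$ at every good time.

**Part (a).** Integrate (8) over $[0,T]$ and use $\mathcal H_T\ge D_T-\delta\ge-\delta$. This proves the bound on the score error.

For any function $\phi$ with $|\phi|\le1$, the function $\psi=\varphi_r(-\,\cdot)*\phi$ satisfies $[\psi]\le C$. By (S3) and duality, at good times,

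$$\|\varphi_r*(\mu_t-\bar f_t)\|_{L^1}\le C\sqrt{D_t}\le C\sqrt\delta.$$

Moreover, $\|\varphi_r*\bar f_t-f_t\|_{L^1}\le C(r^k+1/N)\le C/N$.

Every time in $[0,T]$ lies within $2N^{-3}$ of a good time. By Proposition 2, the map $t\mapsto\varphi_r*\mu_t-f_t$ is $CN/r$-Lipschitz in $L^1$. The bound therefore extends to all $t\le T$.

**Part (b).** On the complement of our event, we still have $\mathcal H_t\le Cr^{-3}$. Therefore

$$\mathrm{KL}(F_t\,\|\,\bar f_t^{\otimes N})=N\,\mathbb E\mathcal H_t\le CN\delta.$$

The law $F_t$ is exchangeable. By superadditivity of relative entropy with respect to a product measure, its $n$-particle marginal has relative entropy at most $Cn\delta$ with respect to $\bar f_t^{\otimes n}$. The total variation distance between $\bar f_t^{\otimes n}$ and $f_t^{\otimes n}$ is at most $n/N\le\sqrt{n\delta}$. Pinsker's inequality completes the proof. ∎

## S6 Proof of Theorem 2

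By (S8) and (S11), $\|\partial_{il}\hat s\|\le Cr^{19}(1+\|\hat s\|)$. With Proposition 2, this shows that every entry of the Jacobian $\nabla U$ is $O(N)$. Its Hilbert–Schmidt norm is therefore $O(N^2)$. Hence $V\mapsto V+\tau U(V)$ is a diffeomorphism, and

$$\log\det(I+\tau\nabla U)=\tau\operatorname{div}U+O(\tau^2N^4).$$

By Assumption 1 and (1), the derivatives of $f$ in $(t,v)$ through order two are $O(m)$. So the second derivatives of $\log\bar f$ in $(t,v)$ are $O(N^2)$. Define $\mathcal H_t$ using the density of the Euler iterates. Since $|U_i|\le CN$, Taylor's formula gives

$$\mathcal H_{t+\tau}-\mathcal H_t\le\tau\Psi(t,V(t))+C\tau^2N^4=\tau\{\Psi(t,V(t))+C/N\}.$$

Proposition 3 holds for every configuration, and the proof of Lemma 2 applies to any joint density. By a union bound, all $O(N^5)$ grid times are good with probability at least $1-\exp(-N^{32/k})$.

The discrete Gronwall inequality, applied inductively while $y\le r^6$, gives $\mathcal H_t\le C\delta$ and $D_t\le C\delta$ at every grid time. The conclusions follow as in Section S5. ∎

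## References

Banerjee, S., Balasubramanian, K. and Ghosal, P. (2025). Improved finite-particle convergence rates for Stein variational gradient descent. *ICLR*. arXiv:2409.08469.

Beale, J. T. and Majda, A. (1982). Vortex methods II: Higher order accuracy in two and three dimensions. *Math. Comp.* 39.

Carrillo, J. A., Delgadino, M. G., Desvillettes, L. and Wu, J. (2024). The Landau equation as a gradient flow. *Anal. PDE* 17.

Carrillo, J. A., Delgadino, M. G. and Wu, J. (2023). Convergence of a particle method for a regularized spatially homogeneous Landau equation. *Math. Models Methods Appl. Sci.* 33.

Carrillo, J. A., Feng, X., Guo, S., Jabin, P.-E. and Wang, Z. (2024). Relative entropy method for particle approximation of the Landau equation for Maxwellian molecules. Preprint.

Carrillo, J. A., Hu, J., Wang, L. and Wu, J. (2020). A particle method for the homogeneous Landau equation. *J. Comput. Phys. X* 7.

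de Boor, C. and Fix, G. J. (1973). Spline approximation by quasiinterpolants. *J. Approx. Theory* 8.

Degond, P. and Mustieles, F.-J. (1990). A deterministic approximation of diffusion equations using particles. *SIAM J. Sci. Stat. Comput.* 11.

Feng, X. and Wang, Z. (2025). Kac's program for the Landau equation. Preprint.

Fournier, N. (2010). Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential. *Comm. Math. Phys.* 299.

Fournier, N. and Guillin, A. (2017). From a Kac-like particle system to the Landau equation for hard potentials and Maxwell molecules. *Ann. Sci. Éc. Norm. Supér.* 50.

Fournier, N. and Hauray, M. (2016). Propagation of chaos for the Landau equation with moderately soft potentials. *Ann. Probab.* 44.

Guillen, N. and Silvestre, L. (2025). The Landau equation does not blow up. *Acta Math.* 234.

He, Y., Balasubramanian, K., Banerjee, S. and Ghosal, P. (2026). Finite-particle rates for regularized Stein variational gradient descent. arXiv:2602.05172.

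Henderson, C., Snelson, S. and Tarfulea, A. (2019). Local existence, lower mass bounds, and a new continuation criterion for the Landau equation. *J. Differential Equations* 266.

Huang, Y. and Wang, L. (2024). JKO for Landau: A variational particle method for homogeneous Landau equation. Preprint.

Huang, Y. and Wang, L. (2025). A score-based particle method for homogeneous Landau equation. *J. Comput. Phys.*

Hyvärinen, A. (2005). Estimation of non-normalized statistical models by score matching. *J. Mach. Learn. Res.* 6.

Ilin, V. and Hu, J. (2025). Stability of the spatially homogeneous Landau equation in relative entropy and applications to score-based numerical methods. Preprint.

Ilin, V., Hu, J. and Wang, Z. (2025). Transport based particle methods for the Fokker–Planck–Landau equation. *Commun. Math. Sci.*

Jabin, P.-E. and Wang, Z. (2018). Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. *Invent. Math.* 214.

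Li, Y. and Turner, R. E. (2018). Gradient estimators for implicit models. *ICLR*.

Luo, J., Banerjee, T., Mukherjee, G. and Sun, W. (2023). Empirical Bayes estimation with side information: A nonparametric integrative Tweedie approach. arXiv:2308.05883.

Maoutsa, D., Reich, S. and Opper, M. (2020). Interacting particle solutions of Fokker–Planck equations through gradient-log-density estimation. *Entropy* 22.

Tabary, C. (2025a). Propagation of chaos for the Landau equation with very soft and Coulomb potentials. Preprint.

Tabary, C. (2025b). Weak-strong uniqueness for the Landau equation by a relative entropy method. Preprint.
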